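# Complex six-spheres: a sharp Oka criterion and the failure of Gromov ellipticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Du–Guo–Kusakabe–Xie proved that Alpöge's torus-fibred threefolds are Oka. We extend this to a necessary and sufficient criterion for all proper torus fibrations over Riemann surfaces, with arbitrary singular fibres and without assuming a section. We also answer Chen's question on ellipticity: no complex structure on $S^6$ is elliptic or subelliptic. This follows from a theorem valid in every dimension: a simply connected compact subelliptic manifold is Moishezon or carries a holomorphic circle action without fixed points.

## 1. Introduction

A *local spray* on a complex manifold $X$ consists of a holomorphic vector bundle $E\to X$ and a holomorphic map $s$ from a neighbourhood of its zero section to $X$, with $s(0_x)=x$. Let $s':E\to T_X$ be its fibre derivative along the zero section. A finite family $(E_j,s_j)$ is *dominating* if $\bigoplus s_j'$ is surjective.

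The manifold $X$ is *subelliptic* if it has a dominating family with each $s_j$ defined on all of $E_j$. It is *elliptic* if one such spray suffices. Subelliptic manifolds are Oka [F].

### Previous results

Alpöge [Al] constructed compact threefolds $Y_{c_0}$, $\operatorname{Im}c_0<0$, fibred in two-tori over $\mathbb P^1$, and identified them smoothly with $S^6$; see also [E]. Further complex structures on $S^6$ are constructed in [LR, V1, V2].

* Chen [C] and Du–Guo–Kusakabe–Xie [DGKX] proved that every $Y_{c_0}$ is Oka. The latter also treat point blow-ups and small deformations. Chen asks whether $Y_{c_0}$ is elliptic [C, Question 10.1], and excludes dominating sprays on trivial bundles.
* An–Du–Guo–Wang–Xie gave a local characterization of Oka manifolds [A1]. They deduced that a proper torus fibration over a Riemann surface *with a holomorphic section* has Oka total space exactly when the base is Oka [A2]. A fibration of $S^6$ has no section, since $H_2(S^6)=0$.
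* Projective Oka manifolds are elliptic, by Forstnerič–Lárusson [FL]. Kusakabe–Matsumura [KM] showed that one-point blow-ups of tori, and Kummer surfaces, have no dominating local spray when their algebraic dimension is zero.

### New results

A *torus fibration* is a proper surjective holomorphic map $f:X\to B$ from a connected complex manifold to a Riemann surface which, outside a closed discrete set $\Sigma\subset B$, is a submersion with complex tori as fibres. Let $m_b$ be the least multiplicity of a component of the divisor $f^*b$.

The orbifold $(B,m)$ is *hyperbolic* if there is a Galois branched covering from the disc to $B$ with local degree $m_b$ over each $b$. For compact $B$, this means $\sum_b(1-1/m_b)>\chi(B)$.

**Theorem A.** *The total space of a torus fibration is Oka if and only if $(B,m)$ is not hyperbolic.*

For $Y_{c_0}$ the only nontrivial multiplicities are $3$ and $4$, and $2/3+3/4<2$. Thus Theorem A contains the main theorems of [C]. It also contains the theorem of [A2] quoted above, because a section forces $m\equiv1$.

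Write $a(X)$ for the algebraic dimension.

**Theorem B.** *Let $X$ be a compact connected complex $n$-manifold with a dominating family of local sprays.*

1. *There is a locally constant sheaf $\mathfrak k$ of finite-dimensional Lie algebras of holomorphic vector fields on $X$ with the following properties. Its sections annihilate all global meromorphic functions, commute with all global meromorphic vector fields, and span a subspace of dimension $n-a(X)$ at a general point.*
2. *If $X$ is simply connected, then $X$ is Moishezon, or a circle acts on $X$ by biholomorphisms without fixed points.*

**Corollary C.** *Let $X$ be any complex manifold homeomorphic to $S^6$.*

1. *$X$ has no dominating family of local sprays. In particular it is neither elliptic nor subelliptic.*
2. *If $X$ has a torus fibration in which every fibre has irreducible support or a component of multiplicity one, then $X$ is Oka. The condition on fibres is automatic if the monodromy invariants in $H^1(F,\mathbb Q)$, for a general fibre $F$, have dimension at most one.*

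So the answer to Chen's question is negative, and "Oka" cannot be strengthened to "subelliptic" for any complex six-sphere. Part 2 needs no information about periods or gluing maps. We do not decide whether every complex structure on $S^6$ is Oka.

**Corollary D.** *For a simply connected compact Kähler manifold, the following are equivalent: it is elliptic; it is subelliptic; it is projective and Oka. In particular, no nonprojective K3 surface is subelliptic.*

### Tools and credit

Besides textbook facts, the proofs of Theorems A and B use three results.

**(T1)** [A1, Theorem 1.8 and the remark following it.] Let $X$ be a connected complex $n$-manifold. Suppose that for every $x$ outside a proper closed analytic subset there is a holomorphic map $\Phi:\mathbb C^n\to X$ with $\Phi(0)=x$ and $d\Phi_0$ invertible. Then $X$ is Oka.

**(T2)** [IK] If a compact torus of real dimension $d$ acts faithfully by biholomorphisms on a compact connected complex $d$-manifold and has a fixed point, then the manifold is equivariantly biholomorphic to a smooth toric variety.

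**(T3)** [BM] Reduced complex spaces have canonical resolutions, given over relatively compact sets by finite sequences of blow-ups. They are isomorphisms over the smooth locus, and their centres are invariant under automorphisms. Hence group actions lift.

The result (T1) comes from a recent preprint. It is used only for sufficiency in Theorem A, and hence for Corollary C(2).

The proof of Theorem A follows the approach of Buzzard–Lu to dominating elliptic surfaces [BL], with Campana's multiplicities [Ca] and the fibre translations used in [A2]. For Theorem B, the idea of extracting meromorphic functions from the Taylor coefficients of a spray appears in [KM]. The link between Killing fields of rigid geometric structures and the algebraic reduction is due to Dumitrescu [D], building on Gromov; see also [DM] for the commutativity argument. The main new points are that sprays force rigidity (Lemma 4.2), and that they carry Killing fields across all poles (Lemma 4.4).

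## 2. Proof of Theorem A

### Necessity

If $X$ is Oka, approximating a small disc transverse to a fibre gives an entire curve $h:\mathbb C\to X$ with $g=f\circ h$ nonconstant. At every point over $b$, the local degree of $g$ is at least $m_b$.

Suppose $(B,m)$ is hyperbolic. Its Poincaré metric has curvature $-1$, and its density is comparable to $|t|^{1/m_b-1}$ in a coordinate $t$ centred at $b$. The pullback by $g$ is smooth and positive where the local degree equals $m_b$. It extends continuously by zero where the degree is larger. We obtain a nonzero continuous pseudometric on $\mathbb C$ that is smooth of curvature $-1$ wherever it is positive. This contradicts the Ahlfors–Schwarz lemma.

### Sufficiency

Suppose $(B,m)$ is not hyperbolic. By uniformization, either its orbifold universal cover is $\mathbb C$ or $\mathbb P^1$, or $B=\mathbb P^1$ and the points with $m_b>1$ can be placed in $\{0,\infty\}$. In the first case let $g$ be the covering map, restricted to $\mathbb C$. In the second case let $g=\exp$.

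In both cases $g:\mathbb C\to B$ omits at most two points and has local degree $m_{g(w)}$ at each $w$. Put $S=g^{-1}(\Sigma)$, a closed discrete set.

*Step 1: translations.* The sheaf $f_*(\ker df)$ is coherent by Grauert's theorem. It is torsion-free, so it is the sheaf of sections of a vector bundle $V$ on $B$. For $b\notin\Sigma$, base change identifies $V_b$ with the space of translation fields of the torus $X_b$.

A local frame of $V$ consists of commuting vector fields that annihilate $f$. They are complete because $f$ is proper. Their flows define a holomorphic fibrewise action
$$V\times_BX\to X,\qquad (v,x)\mapsto x+v.$$
The action is independent of the frame over $B\setminus\Sigma$, hence everywhere. For $b\notin\Sigma$ and $x\in X_b$, the map $v\mapsto x+v$ is the universal covering of $X_b$.

*Step 2: a continuous lift of $g$.* Let $p\in S$ and $b=g(p)$. Near a general point of a component of multiplicity $m_b$, there are coordinates in which $f=z_1^{m_b}$. Since $g$ has local degree $m_b$ at $p$, it lifts holomorphically to $X$ near $p$.

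Choose a locally finite family of open discs $D_p\ni p$ with disjoint closures, on which these lifts are defined. The set $R=\mathbb C\setminus\bigcup D_p$ is a connected noncompact surface with boundary, and $g^*X$ is a topological torus bundle over $R$. The only obstruction to extending the given section from $\partial R$ to $R$ lies in $H^2(R,\partial R;\Lambda)$, where $\Lambda$ is the local system of fundamental groups of the fibres.

By Poincaré–Lefschetz duality this group is the Borel–Moore group $H_0^{BM}(R;\Lambda)$, which vanishes because $R$ is connected and noncompact. Thus $g$ has a continuous lift $\sigma^0:\mathbb C\to X$ that is holomorphic on each $D_p$.

*Step 3: a holomorphic lift.* There is an open cover $(U_i)$ of $\mathbb C$, with holomorphic lifts $\sigma_i$ of $g$ and continuous sections $u_i$ of $g^*V$ on $U_i$, such that
$$\sigma^0=\sigma_i+u_i.$$
Indeed, on $D_p$ take $\sigma_i=\sigma^0$ and $u_i=0$. Near $w\notin S$, take a holomorphic lift through $\sigma^0(w)$ on a small disc avoiding $S$, and invert the local biholomorphism $v\mapsto\sigma_i+v$ from $g^*V$ to $g^*X$.

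Overlaps of distinct members of the cover avoid $S$, and on them $\sigma_j=\sigma_i+(u_i-u_j)$. Hence the cocycle $u_i-u_j$ is holomorphic. Since $H^1(\mathbb C,g^*V)=0$, it equals $h_i-h_j$ for holomorphic sections $h_i$. The maps $\sigma_i+h_i$ glue to a holomorphic lift $\sigma:\mathbb C\to X$.

*Step 4: domination.* The bundle $g^*V$ is holomorphically trivial. Therefore
$$\Phi(w,v)=\sigma(w)+v$$
is an entire map $\mathbb C^{\dim X}\to X$. For $w\notin S$, it maps $\{w\}\times V_{g(w)}$ onto $X_{g(w)}$. It has invertible differential at these points, since $g'(w)\ne0$. The remaining fibres form a proper closed analytic subset of $X$, so (T1) applies. ∎

## 3. Differential invariants

In Sections 3–5, $X$ is compact and connected of dimension $n$. We write $\mathcal M_x$ for the field of meromorphic germs at $x$. A *meromorphic germ* of a coherent sheaf is an element of its stalk tensored with $\mathcal M_x$. Sprays are not used in this section.

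Let $D_k$ be the group of $k$-jets of automorphisms of $(\mathbb C^n,0)$. Let $H$ be $D_k$ or $D_k\times GL_N$. It is Zariski open in an affine space with coordinates $y$, and its multiplication is polynomial.

For a holomorphic principal $H$-bundle $Q\to X$, let $\mathbb K(Q)$ be the field of meromorphic functions on $Q$ that, in small trivializations $U\times H$, are quotients of elements of $\mathcal O(U)[y]$. This field is stable under the right translations $R_h$, $h\in H$.

Sections of the vector bundle $\operatorname{At}(Q)=TQ/H$ on $X$ are invariant vector fields on $Q$. Let $\mathcal R(Q)$ be the subsheaf of those that annihilate $\mathbb K(Q)$.

Choose $\phi_1,\dots,\phi_m\in\mathbb K(Q)$ with generically independent differentials and $m$ maximal. A vector field annihilates $\mathbb K(Q)$ if and only if it annihilates the $\phi_i$. Write locally $\phi_i=p_i/q_i$. Expanding the equations $q_i\,\eta p_i-p_i\,\eta q_i=0$ in $y$ gives finitely many linear equations for $\eta$, with holomorphic coefficients. Thus $\mathcal R(Q)$ is coherent. Considering the points where this system has maximal rank, we also obtain:

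**(†)** For almost every $x$, no $q_i(x,\cdot)$ vanishes identically, $\mathcal R(Q)$ is a subbundle near $x$, and its fibre consists of the vectors in $\operatorname{At}(Q)_x$ that annihilate all $\phi_i$ along $Q_x$.

**Lemma 3.1.** *Let $Q\to Q'$ be induced by a surjective homomorphism $H\to H'$ that is a coordinate projection $(y,z)\mapsto y$. Then $\mathcal R(Q)\to\mathcal R(Q')$ is surjective on meromorphic germs at every $x$.*

*Proof.* Put $L_x=\mathcal M_x(y)$, so that $\mathbb K(Q')\subset L_x$ and $\mathbb K(Q)\subset L_x(z)$.

Consider finitely many elements of $\mathbb K(Q)$. After clearing denominators and expanding in $z$, their linear dependence over $L_x$ becomes the vanishing of minors of a matrix over $\mathcal O(U)[y]$. By the identity theorem, this condition does not depend on $x$.

A minimal dependent subset satisfies a unique relation with first coefficient $1$. Its coefficients are given locally by Cramer's rule and glue by uniqueness, so they lie in $\mathbb K(Q')$. Applying this to monomials shows that a transcendence basis $\psi_1,\dots,\psi_r$ of $\mathbb K(Q)$ over $\mathbb K(Q')$ remains algebraically independent over $L_x$. Hence the matrix $(\partial\psi_i/\partial z_j)$ has rank $r$.

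Let $\eta'$ be a meromorphic germ of $\mathcal R(Q')$. We can choose $b_j\in L_x(z)$ so that
$$\delta=\eta'+\sum_j b_j\,\partial/\partial z_j$$
annihilates every $\psi_i$. Then $\delta$ annihilates $\mathbb K(Q')(\psi_1,\dots,\psi_r)$, and therefore also its algebraic extension $\mathbb K(Q)$.

Choose $h_0\in H$ such that the denominators of $\delta$ do not vanish identically on $U\times\{h_0\}$. Let $\eta$ be the invariant meromorphic field that equals $\delta$ along this section. It lifts $\eta'$. For $\phi\in\mathbb K(Q)$ and general $(u,h)$,
$$(\eta\phi)(u,h_0h)=\delta(\phi\circ R_h)(u,h_0)=0.\qquad∎$$

Let $P_k\to X$ be the principal $D_k$-bundle of $k$-jets at $0$ of local biholomorphisms $c:(\mathbb C^n,0)\to X$. A local vector field $\xi$ prolongs to an invariant field on $P_k$. This identifies $\operatorname{At}(P_k)$ with the jet bundle $J^kT_X$, the prolongation corresponding to $j^k\xi$. Put
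$$\mathbb K_k=\mathbb K(P_k),\qquad \mathcal R_k=\mathcal R(P_k)\subset J^kT_X.$$
Here $\mathbb K_0$ is the field of meromorphic functions on $X$, so $\mathcal R_0$ has rank $n-a(X)$. By Lemma 3.1, the projections $\pi:\mathcal R_{k+1}\to\mathcal R_k$ are surjective on meromorphic germs.

In local coordinates, write a jet as $(\eta_\alpha)$, so that $j^k\xi=(\partial^\alpha\xi)_{|\alpha|\le k}$. The Spencer operators $S_i:J^{k+1}T_X\to J^kT_X$ are defined by
$$(S_i\eta)_\alpha=\partial_i\eta_\alpha-\eta_{\alpha+1_i}.$$
They commute with each other and with $\pi$, and satisfy $S_i(h\eta)=(\partial_ih)\pi\eta+hS_i\eta$. Their common kernel consists of the sections $j^{k+1}\xi$.

**Lemma 3.2.** $S_i\mathcal R_{k+1}\subset\mathcal R_k$.

*Proof.* For $\phi\in\mathbb K_k$, the total derivatives
$$(\mathsf D_a\phi)(j_0^{k+1}c)=\frac{\partial}{\partial u_a}\Big|_{u=0}\phi\bigl(j_0^k\,c(u+\cdot)\bigr)$$
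belong to $\mathbb K_{k+1}$. The operators $\mathsf D_a$ commute with prolonged vector fields. For every section $\eta$ of $J^{k+1}T_X$ we have
$$\mathsf D_a\bigl((\pi\eta)\phi\bigr)-\eta(\mathsf D_a\phi)=\sum_i\frac{\partial c_i}{\partial u_a}(0)\,(S_i\eta)\phi.$$
For $\eta=h\,j^{k+1}\xi$ this is the Leibniz rule, and every section is locally a sum of such terms.

If $\eta\in\mathcal R_{k+1}$, the left side vanishes. Since $dc_0$ is invertible, each $(S_i\eta)\phi$ vanishes. ∎

## 4. Proof of Theorem B(1)

Assume from now on that $X$ has a dominating family of local sprays.

Let $(E,s)$ be one of them, and let $\operatorname{Fr}E$ be the frame bundle of $E$. A section $A$ of $\operatorname{At}(\operatorname{Fr}E)$ is a vector field on $E$ whose local flow is linear on fibres. The section $ds(A)$ of $s^*T_X$ depends $\mathcal O_X$-linearly on $A$. We expand it in the fibre variable $e$.

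For a section $\eta$ of $J^kT_X$, let $\eta\circ s$ denote the family of $k$-jets at $e=0$ of the maps $E_u\ni e\mapsto\eta_u(s(e))$, where $\eta_u$ is the jet at $u$.

**Lemma 4.1.** *Fix $x\in X$, and consider meromorphic germs at $x$.*

1. *For every germ $\eta$ of $\mathcal R_k$ there is a germ $A$ with $ds(A)=\eta\circ s+O(|e|^{k+1})$.*
2. *There is $k_0$ such that $ds(A)=O(|e|^{k_0+1})$ implies $ds(A)=0$.*

*Proof.* (1) A point of $Q=P_k\times_X\operatorname{Fr}E$ over $u$ consists of a jet $j_0^kc$ and a frame $b:\mathbb C^N\to E_u$. The Taylor coefficients of $c^{-1}\circ s\circ b$ of order at most $k$ are elements of $\mathbb K(Q)$. By Lemma 3.1, $\eta$ lifts to a pair $(\eta,A)$ that annihilates them.

At a general point $u$ near $x$, choose a vector field $\xi$ with $j^k_u\xi=\eta_u$. Choose a section of $\operatorname{At}(\operatorname{Fr}E)$ that covers $\xi$ and equals $A$ at $u$. Let $\psi_\tau$ and $\Psi_\tau$ be their flows. Then
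$$\frac{d}{d\tau}\Big|_{\tau=0}c^{-1}\circ\psi_\tau^{-1}\circ s\circ\Psi_\tau\circ b=dc^{-1}\bigl(ds(A)-\xi\circ s\bigr)\circ b.$$
The $k$-jet of the left side vanishes, which proves (1).

(2) The conditions $ds(A)=O(|e|^{k+1})$ define a decreasing sequence of subspaces of a finite-dimensional $\mathcal M_x$-vector space. This sequence stabilizes. ∎

**Lemma 4.2.** *There is $l$ such that $\pi:\mathcal R_{k+1}\to\mathcal R_k$ is bijective on meromorphic germs for all $k\ge l$.*

*Proof.* By coherence and Lemma 3.1, it suffices to prove injectivity at one point $x$. Take $k_0$ valid at $x$ for all sprays of the family.

Let $\mathfrak s_k$ be the kernel of $\mathcal R_k\to\mathcal R_{k-1}$ on meromorphic germs at $x$. Its elements are homogeneous polynomial maps $\mathcal M_x^n\to\mathcal M_x^n$ of degree $k$. On these, $-S_i$ is differentiation in the $i$-th polynomial variable. By Lemma 3.2,
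$$\partial_v\mathfrak s_{k+1}\subset\mathfrak s_k\qquad\text{for all }v\in\mathcal M_x^n.$$

For $\eta\in\mathfrak s_k$, the $k$-jet $\eta\circ s$ is $\eta(s'e)$. If $k>k_0$, the germ $A$ of Lemma 4.1(1) satisfies $ds(A)=0$ by Lemma 4.1(2). So $\eta$ vanishes on the image of $s'$. By domination, there is a basis $v_1,\dots,v_n$ of $\mathcal M_x^n$ at which all elements of $\mathfrak s_k$ vanish, for every $k>k_0$.

Now let $k>nk_0$, $\eta\in\mathfrak s_k$ and $|\alpha|=k$. Some $\alpha_i$ exceeds $k_0$. The polynomial $\zeta=\prod_{j\ne i}\partial_{v_j}^{\alpha_j}\eta$ lies in $\mathfrak s_{\alpha_i}$, so
$$\partial_{v_1}^{\alpha_1}\cdots\partial_{v_n}^{\alpha_n}\eta=\alpha_i!\,\zeta(v_i)=0.$$
Hence $\eta=0$. ∎

Define $\mathfrak k$ to be the sheaf of holomorphic vector fields $\xi$ with $j^k\xi\in\mathcal R_k$ for all $k$. It is closed under brackets and under analytic continuation, and its sections annihilate $\mathbb K_0$.

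If $v$ is a global meromorphic vector field, the components of $j^1_0c\mapsto dc_0^{-1}(v)$ lie in $\mathbb K_1$. Their invariance under the flow of $\xi\in\mathfrak k$ says that $[\xi,v]=0$.

**Lemma 4.3.** *On a dense open set, $j^l$ induces an isomorphism $\mathfrak k\otimes_{\mathbb C}\mathcal O\cong\mathcal R_l$. On this set, $j^k\mathfrak k$ spans the meromorphic germs of $\mathcal R_k$ for every $k$.*

*Proof.* Let $\iota$ be the meromorphic inverse of $\pi$ at levels $\ge l$. Work on the dense open set where $\mathcal R_l$ is a subbundle and $\iota:\mathcal R_l\to\mathcal R_{l+1}$ is holomorphic. By Lemma 3.2, the operators $\nabla_i=S_i\iota$ define a connection on $\mathcal R_l$. It is flat, because $\nabla_i\nabla_j=S_iS_j\iota^2$.

If $\eta$ is flat, then $S_i\iota^{r+1}\eta=\iota^r\nabla_i\eta=0$ for all $r\geq 0$. Thus $\iota^r\eta=j^{l+r}\xi$, where $\xi$ is the order-zero part of $\eta$. In particular $\xi\in\mathfrak k$. Conversely, $j^l\xi$ is flat for every $\xi\in\mathfrak k$.

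This proves the first assertion. The second follows from Lemma 4.2 for $k\ge l$, and from Lemma 3.1 for $k<l$. ∎

The next lemma completes the proof of Theorem B(1).

**Lemma 4.4.** *The sheaf $\mathfrak k$ is locally constant on all of $X$.*

*Proof.* Fix $x_0\in X$. Choose sprays $s_1,\dots,s_n$ from the family, with repetitions allowed, and local sections $e_i$ of their bundles, such that the vectors $s_i'e_i(x_0)$ form a basis. Put
$$\theta_i(u,w)=s_i(w\,e_i(u)).$$
Choose a neighbourhood $V$ of $x_0$ and a disc $\Delta\ni0$ so small that each $\theta_i$ maps $V\times\Delta$ into one coordinate chart and each $\theta_i(\cdot,w)$ is locally biholomorphic.

Let $x\in V$ and $\xi\in\mathfrak k_x$. Apply Lemma 4.1(1) at $x$ to $s_i$ and $j^k\xi$, obtaining germs $A_k$. By Lemma 4.1(2), $ds_i(A_k)$ is independent of $k$ for large $k$. So a single meromorphic germ $A$ satisfies
$$ds_i(A)=\xi\circ s_i.$$

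Choose a small connected neighbourhood $U$ of $x$ and a nonzero $h\in\mathcal O(U)$ with $hA$ holomorphic. The field $hA$ is defined on whole fibres of the bundle. Hence $ds_i(A)$ extends $\xi\circ\theta_i$ to a meromorphic map $\Xi$ on all of $U\times\Delta$, with $h\Xi$ holomorphic.

Any polar component of $\Xi$ has the form $C\times\Delta$, with $C$ a component of $\{h=0\}$. It would meet $U\times\{0\}$, near which $\Xi=\xi\circ\theta_i$ is holomorphic. Thus $\Xi$ has no poles.

By the identity theorem, $d\Xi$ vanishes on $\ker d\theta_i$. Since $\theta_i$ is a submersion, locally $\Xi=\tilde\xi\circ\theta_i$ for a unique germ of vector field $\tilde\xi$. These germs are analytic continuations of $\xi$, so they lie in $\mathfrak k$. Writing $|\mathfrak k|$ for the étalé space, we have constructed a map
$$\tilde\theta_i:|\mathfrak k|_V\times\Delta\to|\mathfrak k|$$
that covers $\theta_i$ and is the identity at $w=0$. It is continuous, because it is continuous on each basic open set $\xi(U)\times\Delta$.

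Now put
$$\Theta_x(w_1,\dots,w_n)=\theta_n(\cdots\theta_2(\theta_1(x,w_1),w_2)\cdots,w_n).$$
By the inverse function theorem with parameters, there are a polydisc $P\ni 0$ and a connected neighbourhood $V'$ of $x_0$ with the following property. For all $x\in V'$, the intermediate points stay in $V$, and $\Theta_x$ maps $P$ biholomorphically onto an open set containing $V'$.

Composing the maps $\tilde\theta_i$ and then using $\Theta_x^{-1}$ extends every $\xi\in\mathfrak k_x$ to a section over $V'$. Thus $\mathfrak k(V')\to\mathfrak k_x$ is surjective for all $x\in V'$. It is injective by the identity theorem. ∎

## 5. Proof of Theorem B(2)

Let $X$ be simply connected. Then $\mathfrak k$ is constant. Its space of sections $\mathfrak g$ is abelian, since its elements commute with all global vector fields.

Let $G=\exp\mathfrak g\subset\operatorname{Aut}X$. Write $G=\mathfrak g/\Gamma$, where $\Gamma=\ker\exp$ is discrete. The group $G$ fixes every element of every $\mathbb K_k$. Let $\mathfrak t$ be the real span of $\Gamma$. The compact torus $\mathbb T=\mathfrak t/\Gamma$, possibly trivial, acts faithfully on $X$.

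Suppose $\mathbb T$ has no fixed point. By compactness it has finitely many isotropy Lie algebras, all proper in $\mathfrak t$. An element of $\Gamma$ outside their union generates a circle action without fixed points, as required.

We may therefore assume that **$\mathbb T$ has a fixed point and $d=n-a(X)>0$**. We derive a contradiction in four steps.

### Step 1. General stabilizers are connected

Let $\mathfrak g_x=\{\xi\in\mathfrak g:\xi(x)=0\}$. We claim that $G_x=\exp\mathfrak g_x$ for almost every $x$.

By Lemma 4.3, for almost every $x$ the map $j_x^l$ is injective on $\mathfrak g$, and for every $k$ the space $j_x^k\mathfrak g$ is the fibre of $\mathcal R_k$ described in (†). Fix such an $x$, and let $g\in G_x$.

The differential $dg_x$ is the identity on the subspace $\mathfrak g(x)\subset T_xX$, because $G$ is abelian. It is also the identity on $T_xX/\mathfrak g(x)$, because $\mathfrak g(x)$ is cut out by differentials of $g$-invariant functions. Hence every jet $j_x^kg$ is unipotent. Its logarithm $\eta_k$ is the $k$-jet of a vector field vanishing at $x$, and $\exp(\tau\eta_k)$ is polynomial in $\tau$.

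Let $\phi_i\in\mathbb K_k$ be as in (†), and let $c\in P_{k,x}$ be general. The rational function $\tau\mapsto\phi_i(\exp(\tau\eta_k)c)$ is constant on $\mathbb Z$, hence constant. By (†), $\eta_k=j_x^k\xi_k$ for some $\xi_k\in\mathfrak g_x$.

The logarithms $\eta_k$ are compatible under truncation, so $\xi_k=\xi_l$ for all $k\ge l$. Thus $g$ and $\exp\xi_l$ have the same Taylor series at $x$, and are equal.

### Step 2. The fibres of the algebraic reduction

We first record a fact about (T3): above a $\mathbb T$-fixed point, the resolution has a $\mathbb T$-fixed point. Indeed, the fibre of the blow-up of an invariant ideal $I$ is a nonempty projective subvariety of the projective space associated with $I/\mathfrak mI$. The torus acts linearly on that space, so Borel's fixed point theorem applies.

Let $X\dashrightarrow W$ be an algebraic reduction, with $W$ smooth and projective [U, §3]. It is $G$-invariant. Resolving its graph gives an equivariant modification $X'\to X$ and a $G$-invariant holomorphic map $\rho:X'\to W$ with connected fibres. There is a $\mathbb T$-fixed point $p\in X'$.

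For almost every $x\in X'$, the value $\rho(x)$ is regular, and the fibre $F$ through $x$ is a connected $d$-manifold satisfying
$$h^0(F,K_F^{-m})\le1\qquad\text{for all }m\ge1.$$
Otherwise, generic base change shows that some $\rho_*K_{X'}^{-m}$ has rank at least two. Twisting by a sufficiently ample bundle on $W$ then gives two sections of a line bundle on $X'$ whose quotient is nonconstant on the general fibre. This contradicts the definition of $\rho$.

Choose $\xi_1,\dots,\xi_d\in\mathfrak g$ spanning $T_xF$. Put $\sigma=\xi_1\wedge\dots\wedge\xi_d|_F$ and $O=\{\sigma\ne0\}\subset F$. The set $O$ is connected and $G$-invariant, and all its orbits are open. So it is one orbit, and Step 1 gives
$$O\cong\mathfrak g/(\mathfrak g_x+\Gamma).$$
Comparing the sections $z\sigma^m$ and $\sigma^m$ for large $m$ gives:

**(∗)** Every meromorphic function $z$ on $F$ that is holomorphic on $O$ is constant.

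### Step 3. The open orbit is $(\mathbb C^*)^d$

Near a fixed point of $\mathbb T$, Cartan's linearization theorem gives an invariant chart in which each $\xi\in\mathfrak t$ has the form
$$2\pi i\sum_jw_j(\xi)\,z_j\,\partial/\partial z_j,\qquad w_j\in\operatorname{Hom}(\Gamma,\mathbb Z).$$
The weights $w_j$ span $\mathfrak t^*$, because the action is faithful. So the evaluation map $\mathfrak t\otimes_{\mathbb R}\mathbb C\to T_xX$ is injective at some point, hence at almost every point. Thus $\mathfrak t_{\mathbb C}=\mathfrak t\otimes_{\mathbb R}\mathbb C$ embeds in $\mathfrak g$, and $\mathfrak t_{\mathbb C}\cap\mathfrak g_x=0$.

Suppose a nonzero linear form $\ell$ on $\mathfrak g$ vanishes on $\mathfrak g_x+\mathfrak t_{\mathbb C}$. It defines a nonconstant holomorphic function $z$ on $O$ with $\xi_iz=\ell(\xi_i)$. By Cramer's rule, $\sigma\otimes dz$ extends holomorphically to $F$.

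Laurent expansion at the smooth points of the hypersurface $F\setminus O$ shows that $z\sigma$ is holomorphic there. By Hartogs' theorem it is holomorphic on $F$. This contradicts (∗).

Hence $\mathfrak g=\mathfrak g_x\oplus\mathfrak t_{\mathbb C}$, and the group
$$\mathbb T_{\mathbb C}=\mathfrak t_{\mathbb C}/\Gamma\cong(\mathbb C^*)^d$$
acts simply transitively on $O$.

Call $x\in X'$ *good* if the conclusions of Steps 1–3 hold at $x$. Almost every point is good.

### Step 4. Characters extend meromorphically

Apply Fubini's theorem to the lines through $p$ in a chart. It gives a holomorphic disc $\beta:\Delta\to X'$ with $\beta(0)=p$ and with $\beta(t)$ good for almost every $t$. Shrink $\Delta$ so that $\rho(\beta(t))$ is a regular value for all $t\ne0$.

The closure in $\Delta\times X'$ of
$$\{(t,y):t\ne0,\ \rho(y)=\rho(\beta(t))\}$$
is an irreducible invariant analytic set containing $(0,p)$. Resolve it by (T3). We obtain a connected $(d+1)$-manifold $Z$ with a faithful $\mathbb T_{\mathbb C}$-action, and a proper invariant map $h:Z\to\Delta$. For $t\neq0$, the fibre $Z_t$ is the fibre of $\rho$ through $\beta(t)$. The fibre $Z_0$ contains a fixed point, and it is connected by Stein factorization.

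*Claim: the closure of every $\mathbb T_{\mathbb C}$-orbit in $Z_0$ contains a fixed point.*

Let $C$ be an irreducible component of $Z_0$ that contains a fixed point. Suppose a circle in $\mathbb T$ fixes $C$ pointwise. Linearize its action at a smooth point of $C$. It rotates a coordinate $z_0$ defining $C$ and fixes the other coordinates. The invariant function $h$ is then independent of $z_0$. Since $h$ vanishes on $C$, it vanishes identically, which is absurd.

Thus $\mathbb T$ acts on $C$ with finite kernel. The resolution of $C$ has dimension $d$ and contains a fixed point, so it is a complete toric variety by (T2). The claim therefore holds for orbits in $C$. Any other component meeting $C$ is closed and invariant, so it also contains a fixed point. The claim follows from the connectedness of $Z_0$.

Let $N\subset Z$ be the union of linearizing charts at the fixed points. By the claim, the open set $\mathbb T_{\mathbb C}N$ contains $Z_0$. By properness it contains a fibre $F=Z_t$ with $t\ne0$ and $\beta(t)$ good. Identify the open orbit $O\subset F$ with $\mathbb T_{\mathbb C}$, and let $\chi$ be a nontrivial character, regarded as a function on $O$.

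Let $U\subset F$ be a connected open set inside one linearizing chart, with coordinates $z_j$ of weights $w_j$. Put $\chi_j=e^{2\pi iw_j}$. On the connected set $U\cap O$, the function $z_j/\chi_j$ is annihilated by $\mathfrak t_{\mathbb C}$, so it is a constant $c_j$.

Since $\mathbb T$ acts freely on $O$, the characters $\chi_j$ with $c_j\ne0$ generate the character group. Hence $\chi$ is a constant multiple of a Laurent monomial in the corresponding functions $z_j|_U$. So $\chi$ extends meromorphically to $U$.

Finally, $\chi\circ g=\chi(g)\chi$ for $g\in\mathbb T_{\mathbb C}$, and the translates of $F\cap N$ cover $F$. Thus $\chi$ is meromorphic on $F$, holomorphic on $O$, and nonconstant. This contradicts (∗) and proves Theorem B. ∎

## 6. Proofs of the corollaries

**Corollary C(1).** A circle action without fixed points forces the Euler characteristic to vanish, whereas $\chi(S^6)=2$.

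Also, $X$ is not Moishezon. If it were, take a modification $\mu:X'\to X$ with $X'$ projective, a general very ample divisor $H$ on $X'$, and a general complete intersection curve $C$. Then
$$\mu_*H\cdot\mu_*C=\mu^*\mu_*H\cdot C\ge H\cdot C>0,$$
contrary to $b_2(X)=0$. Now apply Theorem B(2).

**Corollary C(2).** Since $X$ is compact and simply connected, $B=\mathbb P^1$. Under the hypothesis, $m_b$ divides every multiplicity in $f^*b$. So, in a coordinate centred at $b$, the map $f$ is locally an $m_b$-th power.

If $(B,m)$ were hyperbolic, $f$ would therefore lift locally to the uniformizing disc. The germs of these lifts form an unramified covering of $X$. There would thus be a nonconstant holomorphic map from $X$ to the disc, which is impossible. By Theorem A, $X$ is Oka.

For the last assertion, let $\Sigma$ have $k\ge1$ points, and let $D=f^{-1}(\Sigma)$ have $r$ irreducible components. Let $\nu$ be the dimension of the monodromy invariants in $H^1(F,\mathbb Q)$. Alexander duality gives $b_1(X\setminus D)=b_4(D)=r$. The Leray sequence over $\mathbb P^1\setminus\Sigma$ gives $b_1(X\setminus D)=k-1+\nu$. If $\nu\le1$, then $r\le k$, so every fibre has irreducible support.

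**Corollary D.** Suppose a circle acts holomorphically on a simply connected compact Kähler manifold. It preserves an averaged Kähler form, and the action is Hamiltonian because $b_1=0$. A maximum of the Hamiltonian is a fixed point.

By Theorem B(2), a subelliptic manifold of this kind is therefore Moishezon. Being Kähler, it is projective, and it is Oka by [F]. Conversely, projective Oka manifolds are elliptic by [FL], and elliptic manifolds are subelliptic. ∎
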